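\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bG}{\mathbb G}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\co}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ug}{\mathfrak g}
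\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\BB}{\mathbf B}
\newcommand{\DD}{\mathbf D}
\newcommand{\MM}{\mathbf M}
\newcommand{\UU}{\mathbf U}
\newcommand{\rr}{\mathbf r}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\sh}{\mathsf h}
\newcommand{\sC}{\mathsf C}
\newcommand{\sdeg}{\mathsf{deg}}
\newcommand{\oE}{\overline{E}}
\newcommand{\wo}{\mathbin{\widehat{\otimes}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\lalg}{\mathrm{lalg}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

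\begin{document}
\title{The full locally analytic socle for $\GL_2(L)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a finite extension of $\Q_p$, and let $\widehat{\Pi}(\rho)$ be the representation of $\GL_2(L)$ attached to a Galois representation $\rho$ by the completed cohomology of a definite unitary group. For $\rho$ generic crystalline, and under the Taylor--Wiles hypotheses, Ding determined which constituents of locally analytic principal series embed in $\widehat{\Pi}(\rho)^{\an}$. We prove that there is no other irreducible subrepresentation. More generally, if $\rho$ is residually absolutely irreducible and de Rham with distinct Hodge--Tate weights, then every non-zero closed subrepresentation of $\widehat{\Pi}(\rho)^{\an}$ contains a locally algebraic representation or a constituent of a principal series. This holds for all $p$ and $L$, and the proof does not use patching.
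\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We show that the companion constituents constructed by Ding \cite{Di} exhaust the locally analytic socle for $\GL_2(L)$, for every finite extension $L$ of $\Q_p$.

\subsection*{Breuil's conjecture and the full socle}
Let $F$ be a CM field with totally real subfield $F^+$, such that the places of $F^+$ above $p$ split in $F$. Let $\UU$ be the unitary group of a totally definite Hermitian plane over $F$. In the introduction we assume that $F^+$ has a single place above $p$, with completion $L$. Fix a tame level $U^p$ and a large finite extension $E$ of $\Q_p$, and let $\widehat{S}(U^p,E)$ be the space of continuous $E$-valued functions on $\UU(F^+)\backslash \UU(\bA_{F^+}^{\infty})/U^p$. A continuous representation $\rho:\Gal_F\to\GL_2(E)$, unramified almost everywhere, defines an ideal $\fm_\rho$ of the Hecke algebra at the good split places. The eigenspace
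\[
\widehat{\Pi}(\rho):=\widehat{S}(U^p,E)[\fm_\rho]
\]
is an admissible Banach representation of $\GL_2(L)$. We write $\rho_L:=\rho|_{\Gal_L}$, and $\overline{\rho}$ for the reduction of $\rho$.

Call $\rho_L$ \emph{generic crystalline} if it is crystalline with distinct Hodge--Tate weights at each embedding and its Frobenius eigenvalues $\alpha,\widetilde{\alpha}$ satisfy $\alpha/\widetilde{\alpha}\neq 1,q^{\pm1}$, where $q$ is the order of the residue field of $L$. Let $\Sigma$ (resp.\ $\widetilde{\Sigma}$) be the set of embeddings $L\hookrightarrow E$ at which the Hodge line is the $\alpha$-eigenline (resp.\ the $\widetilde{\alpha}$-eigenline). To a set $J$ of embeddings Breuil \cite{Br1} attaches irreducible constituents $I(\alpha,J)$ and $I(\widetilde{\alpha},J)$ of locally analytic principal series. In the notation of \cite[\S~1]{Di}, $I(\alpha,J)=I((\delta_J^c)^{\sharp}\delta_B^{-1})$. The representation $I(\alpha,\emptyset)\cong I(\widetilde{\alpha},\emptyset)$ is locally algebraic. Consider the set of isomorphism classes
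\[
\cW(\rho_L):=\{I(\alpha,J)\mid J\subseteq\Sigma\}\cup\{I(\widetilde{\alpha},J)\mid J\subseteq\widetilde{\Sigma}\}.
\]
By the \emph{Taylor--Wiles hypotheses} we mean that $p>2$, $F/F^+$ is unramified, $\UU$ is quasi-split at the finite places, $U^p$ is hyperspecial at the inert places, and $\overline{\rho}|_{\Gal_{F(\zeta_p)}}$ is adequate.

\begin{theorem}[{Ding, \cite[Thm.~1.2]{Di}}]\label{thm:ding}
Assume the Taylor--Wiles hypotheses, that $\widehat{\Pi}(\rho)^{\lalg}\neq0$, and that $\rho_L$ is generic crystalline. The socle $I(\chi)$ of a locally analytic principal series embeds in $\widehat{\Pi}(\rho)^{\an}$ if and only if it belongs to $\cW(\rho_L)$.
\end{theorem}

Breuil, Hellmann and Schraen \cite{BHS} extended this to $\GL_n$. There are further extensions to non-regular weights \cite{Wu}, to potentially crystalline representations \cite{BD} and to the Steinberg case \cite{He}. These results go through eigenvarieties, so they only detect subrepresentations with a non-zero Jacquet module. When $L\neq\Q_p$ one expects $\widehat{\Pi}(\rho)^{\an}$ to have supersingular constituents, which occur in no principal series, and Theorem \ref{thm:ding} does not exclude them from the socle. The expectation going back to \cite[\S~8]{Br1} is that $\cW(\rho_L)$ accounts for the whole socle.

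For $L=\Q_p$ this follows from the work of Colmez \cite{Co} whenever $p$-adic local-global compatibility is available. For general $L$, Qiu and Su \cite{QS} studied, for unitary Shimura curves, the vectors which are analytic for a single embedding, and P.~Ding \cite{DiP} proved that $\widehat{\Pi}(\rho)^{\an}$ has finite length if $p>2$. To our knowledge the full socle was not known for any $L\neq\Q_p$.

\subsection*{Main results}
Our first result concerns all regular de Rham representations.

\begin{theorem}[cf.\ Corollary \ref{cor:dR}]\label{thm:A}
Suppose that $\overline{\rho}$ is absolutely irreducible and that $\rho_L$ is de Rham with distinct Hodge--Tate weights. Then every non-zero closed subrepresentation of $\widehat{\Pi}(\rho)^{\an}$ contains, after a finite extension of $E$, an irreducible locally algebraic representation or an irreducible constituent of a locally analytic principal series.
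\end{theorem}

In the crystalline case this gives the following strengthening of Theorem \ref{thm:ding}.

\begin{theorem}[cf.\ Theorem \ref{thm:cris}]\label{thm:B}
Suppose that $\overline{\rho}$ is absolutely irreducible and that $\rho_L$ is generic crystalline. Then every non-zero closed subrepresentation of $\widehat{\Pi}(\rho)^{\an}$ contains a member of $\cW(\rho_L)$. In particular, under the hypotheses of Theorem \ref{thm:ding},
\[
\soc_{\GL_2(L)}\widehat{\Pi}(\rho)^{\an}\cong\bigoplus_{I\in\cW(\rho_L)}I^{\oplus m_I},\qquad 1\leq m_I<\infty .
\]
\end{theorem}

\begin{corollary}\label{cor:C}
Suppose that $\overline{\rho}$ is absolutely irreducible. Suppose that $\rho_L$ is either generic crystalline with $\Sigma=\widetilde{\Sigma}=\emptyset$, or de Rham with distinct Hodge--Tate weights and not trianguline over $\oE$. Then every non-zero closed subrepresentation of $\widehat{\Pi}(\rho)^{\an}$, or of the Banach space $\widehat{\Pi}(\rho)$, has non-zero locally algebraic vectors.
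\end{corollary}

In the body of the paper, Theorems \ref{thm:A} and \ref{thm:B} are proved for any number of places above $p$. The inequality $m_I\geq1$ is Theorem \ref{thm:ding}. We do not compute the $m_I$, and we do not treat the cohomology of Shimura curves split at $p$, which is the global setting of \cite{Br1}.

\subsection*{Strategy of the proof}
Let $\pi$ be a closed subrepresentation of $\widehat{\Pi}(\rho)^{\an}$, and let $\sigma$ be an embedding at which $\pi$ has no algebraic vector. The Borel subalgebras of the $\sigma$-component of the Lie algebra are parameterized by $\bP^1$. For $x\in\bP^1$ let $\pi_{\sigma,x}$ be the corresponding space of highest weight vectors of dominant weight. The Jacquet functor uses the points $x\in\bP^1(L)$. We use the other points.

The global step (Theorem \ref{thm:global}) is that $\pi_{\sigma,x}=0$ for all $x\notin\bP^1(L)$. A vector of $\pi_{\sigma,x}$ defines a local Hecke eigenform $\phi$ of non-positive weight on a Shimura curve uniformized by the Drinfeld tower. We give $\phi$ a pole and obtain a class in completed cohomology. Because $\rho$ is de Rham, this class lifts to a Galois invariant class with $B_{\dR}$-coefficients, and this forces a derivative of $\phi$ to extend to the whole curve. Because $\pi$ has no algebraic vector at $\sigma$, the local primitives of this derivative are unique, so they glue. We get a global function which is a non-Eisenstein eigenvector, and such a function is zero.

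The local step (Theorem \ref{thm:local}) is that this vanishing implies finite slope. By Beilinson--Bernstein localisation, each vector of $\pi$ is then a finite sum of vectors supported in arbitrarily small polydiscs. Vectors with disjoint supports cannot cancel, and it follows that $U_p$ is injective on a non-zero finite dimensional subspace.

The idea that the Fontaine operator is a composite of two differential operators is due to Pan \cite{Pa}. It was developed in \cite{QS}, \cite{LSW} and by Jiang \cite{Ji1,Ji2}, who relates it to Vinberg semigroups and deduces classicality theorems for Hilbert modular forms. Lemma \ref{lem:calc} and Proposition \ref{prop:vanish} are an explicit form of this idea for the classes that we need. The passage from $\GL_2(L)$ to the Shimura curve is Scholze's functor \cite{Sc2}, and the comparison of locally analytic vectors in Lemma \ref{lem:identity} is in the spirit of \cite{DRC}. Recovering the coordinate of $\bP^1$ from the action of the Lie algebra, as in \S~\ref{sec:supp}, goes back to \cite{DLB}.

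\section{A criterion for finite slope}

\subsection{Setup and notation}\label{sec:setup}
Let $(L_v)_{v\in S_p}$ be a finite family of finite extensions of $\Q_p$, with rings of integers $\co_v$ and uniformizers $\varpi_v$. Let $E$ contain all their conjugates, and denote by $\varpi$ a uniformizer and by $k_E$ the residue field of $E$. Put $\Sigma_v:=\Hom(L_v,E)$, $\Sigma_p:=\sqcup_v\Sigma_v$ and $G:=\prod_v\GL_2(L_v)$. Locally analytic means locally $\Q_p$-analytic. The Lie algebra of $G$ over $E$ is $\ug=\prod_{\tau\in\Sigma_p}\ug_\tau$ with $\ug_\tau=\mathfrak{gl}_2$. Let $\fs_\tau\subset\ug_\tau$ be $\mathfrak{sl}_2$, with its usual basis $e_\tau,h_\tau,f_\tau$.

Let $K_n\subset G$ be the principal congruence subgroup modulo $p^n$. A vector is called \emph{$n$-analytic} if its orbit map on $K_n$ extends analytically to the affinoid group $\bG_n:=\prod_{\tau}(1+p^nM_2)$. Fix a dominant integral weight $\lambda=(\lambda_{1,\tau},\lambda_{2,\tau})_\tau$, with algebraic representation $L(\lambda)=\otimes_\tau L(\lambda_\tau)$, and put $k_\tau:=\lambda_{1,\tau}-\lambda_{2,\tau}\geq0$.

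For $\sigma\in\Sigma_v$, the group $G$ acts through $\sigma$ on column vectors and on $\bP^1$, the point $x$ being the line spanned by $(x,1)^t$. Put
\[
\Omega_\sigma:=\bP^1(\oE)\setminus\sigma(\bP^1(L_v)).
\]
For a locally analytic representation $\pi$ of $G$, put $\pi_{\oE}:=\pi\otimes_E\oE$. The stabilizer of $x\in\bP^1(\oE)$ in $\fs_\sigma\otimes\oE$ preserves a unique line in $\Sym^{k_\sigma}$ and acts on it by a character. Let $\pi_{\sigma,x}\subseteq\pi_{\oE}$ be the eigenspace for this character. For instance, $\pi_{\sigma,\infty}=\{w\mid e_\sigma w=0,\ h_\sigma w=k_\sigma w\}$.

Let $\emptyset\neq J\subseteq\Sigma_p$ and $S_J:=\{v\mid J\cap\Sigma_v\neq\emptyset\}$. Write $n(b):=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $N_m:=\prod_{v\in S_J}n(p^m\co_v)$. For $v\in S_J$ the operator $U_v:=\sum_{b\in\co_v/\varpi_v}n(b)\diag(\varpi_v,1)$ acts on $N_0$-invariant vectors.

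\begin{theorem}\label{thm:local}
Let $\pi\neq0$ be a strongly admissible locally analytic representation of $G$ with the infinitesimal character of $L(\lambda)$. Suppose that
\begin{enumerate}
\item[(i)] $\pi$ is $\mathrm{U}(\ug_\tau)$-finite for all $\tau\notin J$;
\item[(ii)] $\pi_{\sigma,x}=0$ for all $\sigma\in J$ and $x\in\Omega_\sigma$.
\end{enumerate}
Then $\pi_{\oE}^{N_0}$ has a non-zero finite dimensional subspace which, for every $v\in S_J$, is stable under $\diag(\co_v^\times,\co_v^\times)$, under the centre of $\GL_2(L_v)$ and under $U_v$, and on which $U_v$ is bijective.
\end{theorem}

We keep these hypotheses until the end of the section.

\subsection{Supports}\label{sec:supp}
Fix $\sigma\in J$ and omit it from $e,h,f,k$. Let $\pi^+_\sigma$ be the kernel of the $G$-equivariant operator $2e\otimes f+2f\otimes e+h\otimes h-k$ on $E^2\otimes\pi$. Explicitly,
\begin{equation}\label{eq:plus}
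\pi_\sigma^+=\{(w_1,w_2)\in\pi^2\mid 2ew_1=(h+k)w_2,\ (h-k)w_1=-2fw_2\}.
\end{equation}
For a non-zero column vector $u=(u_1,u_2)^t$ over $\oE$, put $u\wedge(w_1,w_2):=u_1w_2-u_2w_1$. The kernel of $u\wedge\cdot$ on $\pi^+_{\sigma,\oE}$ is $u\otimes\pi_{\sigma,[u]}$. This is clear for $u=(1,0)^t$, and the general case follows by a change of basis. By (ii), $u\wedge\cdot$ is therefore injective for $[u]\in\Omega_\sigma$.

A \emph{disc} is the image of the closed unit disc of $\bP^1$ under an element of $\GL_2(\oE)$. A \emph{polydisc} is a product $\DD=\prod_{\sigma\in J}D_\sigma$ of discs. We denote the unit polydisc by $\BB$.

\begin{definition}
A vector $w\in\pi_{\oE}$ is \emph{$\sigma$-supported} in a disc $D$ if there is a function $u\mapsto R(u)\in\pi^+_{\sigma,\oE}$, defined for $[u]\notin D$ and homogeneous of degree $-1$, such that $u\wedge R(u)=w$ and such that $\mu\circ R$ is a rigid analytic section of $\co(-1)$ on $\bP^1\setminus D$ for every continuous linear form $\mu$ on $\pi_\sigma^+$. It is \emph{supported} in $\DD$ if it is $\sigma$-supported in $D_\sigma$ for all $\sigma\in J$.
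\end{definition}

The vectors supported in $\DD$ form a subspace, which grows with $\DD$ and is stable under $\ug_\tau$ for $\tau\notin J$. If $w$ is supported in $\DD$ and $\gamma\in G$, then $\gamma w$ is supported in $\gamma\DD$.

\begin{lemma}\label{lem:indep}
Let $\DD_1,\dots,\DD_m$ be distinct polydiscs whose $\sigma$-components are pairwise equal or disjoint for each $\sigma$. If $w_i$ is supported in $\DD_i$ and $\sum_iw_i=0$, then all the $w_i$ are zero.
\end{lemma}

\begin{proof}
Grouping the terms according to one component at a time, we reduce to the case where the $w_i$ are $\sigma$-supported in pairwise disjoint discs $D_i$. Let $R_i$ be the corresponding functions. By the injectivity noted above, $R_1$ and $-\sum_{i>1}R_i$ agree at the points of $\Omega_\sigma$ where both are defined. These points are Zariski dense in every affinoid. So for each $\mu$ the sections $\mu\circ R_1$ and $-\sum_{i>1}\mu\circ R_i$ glue to a global section of $\co(-1)$, which is zero. Hence $R_1=0$ and $w_1=0$.
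\end{proof}

\subsection{Localisation}
A disc \emph{of level $n$} is a fibre of the reduction map $\bP^1(\co_{\oE})\to\bP^1(\co_{\oE}/p^n)$. A polydisc of level $n$ is a product of such discs.

\begin{proposition}\label{prop:loc}
Let $n\geq2$. There is a $\ug$-stable subspace $\pi_n\subseteq\pi$ containing the $n$-analytic vectors which admits, after a finite extension of $E$, a finite decomposition $\pi_n=\oplus_{\DD}\pi_n(\DD)$ indexed by polydiscs of level $n$, such that:

(1) the vectors of $\pi_n(\DD)$ are supported in $\DD$;

(2) if $\DD\subseteq\BB$ and $\pi_n(\DD)\neq0$, the subspace of $\pi_n(\DD)$ killed by the $e_\sigma$, $\sigma\in J$, is non-zero and finite dimensional.
\end{proposition}

\begin{proof}
Let $\widehat{U}_n$ be the $p$-adic completion of $\mathrm{U}(\prod_\tau p^n\mathfrak{gl}_2(\co_E))$, with $p$ inverted. It is a noetherian Banach algebra, and $\gamma\mapsto\exp(\log\gamma)$ extends to a continuous homomorphism from the distribution algebra $D(K_{n+2},E)$ to $\widehat{U}_n$, with dense image. Put
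\[
Q:=\widehat{U}_n\otimes_{D(K_{n+2},E)}\pi',\qquad \pi_n:=Q'\subseteq\pi .
\]
If $w$ is $n$-analytic, its images under the monomials in $\prod_\tau p^n\mathfrak{gl}_2(\co_E)$ are bounded and $K_{n+2}$ acts on $w$ by the exponential series, so $w\in\pi_n$. As $\pi$ is strongly admissible, $Q$ is a finite $\widehat{U}_n$-module. By (i) it is finite over the closed subalgebra $\widehat{U}_{n,J}$ generated by the $\ug_\sigma$, $\sigma\in J$.

Let $\mathcal{L}$ be the equivariant line bundle on $(\bP^1_{\co_E})^J$ whose sections over $E$ are $\otimes_{\sigma\in J}L(\lambda_\sigma)'$. Let $\cD_n$ be the sheaf of rings generated by $\co$ and by $p^n$ times the first order differential operators on $\mathcal{L}$. Let $\widehat{\cD}_n$ be its $p$-adic completion, with $p$ inverted. On a standard chart it is the completed Weyl algebra $E\langle z_\sigma,\xi_\sigma\rangle_{\sigma\in J}$, where $\xi_\sigma=p^n\partial_\sigma$. The Beilinson--Bernstein theorem of Ardakov and Wadsley says that the global sections functor is exact on coherent $\widehat{\cD}_n$-modules (\cite[Thm.~C]{AW}; see \cite[\S~5.3]{Ar} for arbitrary $p$). Moreover $\Gamma(\widehat{\cD}_n)$ is the quotient of $\widehat{U}_{n,J}$ by the infinitesimal character. This holds for every $p$, because on $\bP^1_{\co_E}$ the sheaves $\co(2j)$, $j\geq0$, are acyclic and the ring $\oplus_jH^0(\co(2j))$ is generated by the image of $\mathfrak{gl}_2(\co_E)$. From a finite presentation of $Q$ we get
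\[
Q=\Gamma(\cM),\qquad \cM:=\widehat{\cD}_n\otimes_{\widehat{U}_{n,J}}Q .
\]

We write the formulas in the chart where all coordinates are finite. The other charts are obtained by exchanging the basis vectors of $E^2$ for some $\sigma$. Let $M$ be the module of sections of $\cM$ on the chart. We claim that $z_\sigma-x$ has dense image on $M\otimes E(x)$ for $x\notin\sigma(\co_v)$. This is clear if $|x|>1$. Otherwise $x\in\Omega_\sigma$. Suppose that a continuous linear form $\mu\neq0$ kills the image. The products of monomials in the $z_\tau$ with elements of $Q$ span a dense subspace of $M$. So after composing $\mu$ with a monomial in the $z_\tau$, $\tau\neq\sigma$, we may assume that $\mu|_Q\neq0$. The stabilizer of $x$ in $\fs_\sigma$ acts on $M/(z_\sigma-x)$ by the same character as on the fibre of $\mathcal{L}$. Hence $\mu|_Q\in\pi_{\sigma,x}$, contrary to (ii).

By Lemma \ref{lem:gf}, the reduction modulo $\varpi$ of a coherent lattice of $\cM$ is killed on each chart by a non-zero polynomial in each $z_\sigma$. So $\cM$ is a finite direct sum of skyscraper sheaves. Accordingly $Q$ is a finite direct sum of modules, each of which is a module over the Weyl algebra of some chart and is finite over $E\langle\xi_\sigma\rangle_{\sigma\in J}$. We apply Lemma \ref{lem:weyl} to these modules, for one $\sigma$ after another. After extending $E$, we get $Q=\oplus_{\DD}Q(\DD)$. Here, if $\DD=\{|z_\sigma-a_\sigma|\leq|p^n|\}$, the module $Q(\DD)$ is finite projective over $E\langle\xi_\sigma\rangle_{\sigma\in J}$, and $z_\sigma-a_\sigma$ has spectral radius at most $|p^n|$ on it.

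Put $\pi_n(\DD):=Q(\DD)'$. The space in (2) is dual to the fibre of $Q(\DD)$ at $\xi=0$, which proves (2). For (1), fix $\sigma$. The transposes of $z_\sigma$ and $-\partial_\sigma$ are operators $z,\partial$ on $\pi_n(\DD)$ with $[\partial,z]=1$, and
\[
e=-\partial,\qquad h=-2z\partial-(k+2),\qquad f=z^2\partial+(k+2)z .
\]
By \eqref{eq:plus}, $(zw,w)\in\pi_\sigma^+$ for all $w\in\pi_n(\DD)$. For $[u]\notin D_\sigma$ put $w_u:=(u_1-u_2z)^{-1}w$. Then $R(u):=(zw_u,w_u)$ is analytic and $u\wedge R(u)=w$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
A disc of level $n$ is either contained in the unit disc or disjoint from it. Hence, by Lemma \ref{lem:indep}, the vectors of $\pi_{n,\oE}$ supported in $\BB$ form the space $\oplus_{\DD\subseteq\BB}\pi_n(\DD)_{\oE}$.

We first find a non-zero vector supported in $\BB$. Take $n$ with $\pi_n\neq0$ and $p^n\geq|J|$, and a non-zero vector supported in a polydisc $\DD$ of level $n$. For $\sigma\in J\cap\Sigma_v$, the disc $D_\sigma$ meets the image of at most one class in $\bP^1(\co_v/p^n)$. So some point of $\bP^1(L_v)$ has its image outside $D_\sigma$ for all these $\sigma$. We move this point to $\infty$, which makes the discs bounded, and then apply a large power of $\diag(\varpi_v,1)$. Doing this for all $v\in S_J$ moves $\DD$ into $\BB$.

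Next we make the vector $N_0$-invariant. For large $n$, the vectors of $\pi_{n,\oE}$ supported in $\BB$ and killed by the $e_\sigma$, $\sigma\in J$, form a non-zero finite dimensional space, by Proposition \ref{prop:loc} (2). It is stable under $\ug_\tau$ for $\tau\notin J$, so it contains a vector $w\neq0$ killed by all the $e_\tau$. Choose $m$ such that $w$ is $m$-analytic. Then $w$ is fixed by $N_m$. Write $w=\sum_{\DD\subseteq\BB}w_{\DD}$ at level $m$. The group $N_m$ preserves each $\DD$, so it fixes each $w_{\DD}$ by Lemma \ref{lem:indep}. Choose $w_{\DD}\neq0$. The translates of $\DD$ by $N_0/N_m$ are distinct, so $\sum_{\gamma\in N_0/N_m}\gamma w_{\DD}$ is non-zero. It is $N_0$-invariant and supported in $\BB$.

Finally, let $H_n$ be the space of $n$-analytic $N_0$-invariant vectors supported in $\BB$. It is non-zero for large $n$, and finite dimensional by Proposition \ref{prop:loc} (2). It is stable under the integral diagonal matrices and under the centre. Let $w\in H_n$ and $v\in S_J$. By the Iwahori factorization of $\bG_n$ and the $N_0$-invariance of $w$, the vector $\diag(\varpi_v,1)w$ is $n$-analytic. So are its translates by $n(b)$, $b\in\co_v$, since $n(b)$ normalizes $\bG_n$. These translates are supported in $\BB$, whence $U_vw\in H_n$. For $\sigma\in J\cap\Sigma_v$ they are $\sigma$-supported in the discs $|x-\sigma(b)|\leq|\varpi_v|$, which are disjoint for distinct $b\in\co_v/\varpi_v$. By Lemma \ref{lem:indep}, $U_v$ is injective on $H_n$. \qed

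\section{Highest weight vectors and Shimura curves}

\subsection{Setup and notation}
Let $F/F^+$ be as in the introduction, now with an arbitrary set $S_p$ of places above $p$. For $v\in S_p$ fix a place $\widetilde{v}\mid v$ of $F$ and put $L_v:=F_{\widetilde{v}}$. We use the notation of \S~\ref{sec:setup}, and $\varepsilon$ is the cyclotomic character.

Let $B$ be a totally definite quaternion algebra over $F^+$ split above $p$, so that $(B\otimes\Q_p)^\times\cong G$. For a sufficiently small tame level $U^p$ put
\[
\cS:=\varprojlim_K B^\times\backslash(B\otimes\bA_{F^+}^\infty)^\times/U^pK,\qquad \Pi:=\mathcal{C}(\cS,E).
\]
If $K\subset G$ is a small compact open subgroup, all points of $\cS$ have the same stabilizer $Z_K$ in $K$. It is central, being the closure of a group of units of $F^+$.

Let $\bT$ be the $E$-algebra of Hecke operators $T_\fq,S_\fq^{\pm1}$, where $\fq$ runs over all but finitely many primes of $F^+$ split in $F$. Let $r:\Gal_F\to\GL_2(E)$ be continuous, absolutely irreducible and unramified above these primes. Let $\fm_r\subseteq\bT$ be generated by $T_\fq-\tr r(\Frob_{\widetilde{\fq}})$ and $\mathrm{N}\fq\cdot S_\fq-\det r(\Frob_{\widetilde{\fq}})$ for all $\widetilde{\fq}\mid\fq$. For $\sigma\in\Sigma_v$ we call $r$ \emph{$\sigma$-de Rham} if the $\sigma$-component of $D_{\dR}(r|_{\Gal_{L_v}})$ has dimension $2$.

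\begin{theorem}\label{thm:global}
Suppose that $r$ is $\sigma$-de Rham. Let $\pi\subseteq\Pi^{\an}[\fm_r]$ be a closed subrepresentation on which the identity matrix of $\ug_\sigma$ acts by $\lambda_{1,\sigma}+\lambda_{2,\sigma}$. If $\pi$ has no non-zero $\mathrm{U}(\ug_\sigma)$-finite vector, then $\pi_{\sigma,x}=0$ for all $x\in\Omega_\sigma$.
\end{theorem}

The proof occupies the remainder of this section. We write $L,\lambda_1,\lambda_2,k$ for $L_v,\lambda_{1,\sigma},\lambda_{2,\sigma},k_\sigma$. Let $C$ be the completion of $\oE$, viewed as an $L$-algebra through $\sigma$. Let $\breve{E}\subset C$ be the completed maximal unramified extension of $E$, and $\cI$ the inertia group of $E$. We enlarge $E$ whenever it is convenient. The symbols $\bB_{\dR}^+$, $\theta$ and $t$ have their usual meaning, $\co$ denotes the completed structure sheaf, and we put $\bB^{[i,j)}:=t^i\bB_{\dR}^+/t^j\bB_{\dR}^+$ and $B^{[i,j)}:=\bB^{[i,j)}(C)$.

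\subsection{Period matrices}
Let $D$ be the quaternion division algebra over $L$, and let $M_\infty$ be the Drinfeld tower at infinite level over $C$. It is also the Lubin--Tate tower at infinite level. It classifies the injections $\co^2\to\co(1/2)$ on the Fargues--Fontaine curve of $L$ whose cokernel is supported at the given untilt (\cite[\S\S~6--7]{SW1}, \cite[Lect.~23--24]{SW2}). Put
\[
G^v:=\prod_{v'\neq v}\GL_2(L_{v'}),\qquad \MM:=M_\infty\times G^v,\qquad G':=D^\times\times G^v .
\]
The group $G'$ acts on $\MM$ on the left, and $G$ acts on the right. For $\tau\in\Sigma_v$ we complete the universal injection along the divisor attached to $\tau$. Using a basis over $\breve{E}$ of the $\tau$-component of the isocrystal, we get a matrix $P_\tau\in M_2(\bB_{\dR}^+(\MM))$. For $\tau\notin\Sigma_v$, let $P_\tau$ be the image under $\tau$ of the relevant component in $G^v$. Write
\[
P:=(P_\tau)_{\tau},\qquad P^\sigma:=(P_\tau)_{\tau\neq\sigma},\qquad P_\sigma=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad \Delta:=ad-bc .
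\]
The following properties restate the description of the two towers in \emph{loc.\ cit.}
\begin{enumerate}
\item[(M1)] $P$ is $\cI$-invariant and $P(\gamma'm\gamma)=\gamma'P(m)\gamma$. The matrices $P_\tau$, $\tau\neq\sigma$, are invertible. The matrix $\theta(P_\sigma)$ has rank one everywhere, and $\upsilon:=\theta(\Delta/t)$ is a unit.
\item[(M2)] The column line of $\theta(P_\sigma)$, with coordinate $y=\theta(c/a)$, makes $\MM$ a pro-\'etale $G$-torsor over $\bP^1$. For $K\subset G$ compact open, $\MM/K$ is a rigid curve, \'etale over $\bP^1$ and defined over $\breve{E}$. One has $|\MM|=\varprojlim|\MM/K|$.
\item[(M3)] The row line of $\theta(P_\sigma)$, with coordinate $\theta(b/a)$, maps $\MM$ onto Drinfeld's upper half plane. For $K'\subset G'$ compact open, $K'\backslash\MM$ is a rigid curve which is \'etale over it. One has $|\MM|=\varprojlim|K'\backslash\MM|$, and functions on $\MM$ are locally limits of functions on these curves.
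\end{enumerate}
The $\sigma$-component $\ug'_\sigma$ of the Lie algebra of $G'$ acts on functions of $P$ through the vector fields
\[
\se=a\partial_c+b\partial_d,\qquad \sff=c\partial_a+d\partial_b,\qquad \sh=[\se,\sff],\qquad \sdeg=a\partial_a+b\partial_b+c\partial_c+d\partial_d .
\]
We use the same letters for the corresponding elements of $\ug'_\sigma$, and put $\sC:=\sh^2-2\sh+4\se\sff$. In the coordinates $(a,z,c,\Delta)$, where $z:=b/a$, we have
\begin{equation}\label{eq:fields}
\se=a\partial_c,\qquad \sff=c\partial_a+\Delta a^{-2}\partial_z,\qquad \sh=a\partial_a-c\partial_c .
\end{equation}
Thus $\sC$ commutes with $\Delta$. On $\{\Delta=0\}$ it acts by $i(i+2)$ on functions homogeneous of degree $i$.

\subsection{Completed cohomology}
Change the invariants of $B$ at $v$ and at one infinite place. Let $X$ be the limit over the levels at $p$ of the resulting Shimura curves over $C$, and let $\widetilde{H}^i$ be their completed cohomology with coefficients in $E$. By \v{C}erednik's uniformization theorem (see \cite[Thm.~6.1]{Sc2}),
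\[
X\cong(\MM\times\cS)/G,
\]
compatibly with $G'$, $\bT$ and $\cI$, where $\cI$ acts trivially on $\cS$.\footnote{The usual conventions differ by the automorphisms $\beta\mapsto\beta/\mathrm{Nrd}(\beta)$ of the two multiplicative groups. They only affect the twist in Lemma \ref{lem:ES}.} So a function on $X$ is a $\Pi$-valued function $f$ on $\MM$ which is \emph{equivariant}, meaning that $f(m\gamma)=\gamma^{-1}f(m)$. The map $y$ descends to $X$, where it is the Hodge--Tate period map. For $V\subseteq\bP^1$ open put $X_V:=y^{-1}(V)$. The primitive comparison theorem \cite[Thm.~5.1]{Sc1} gives, by passage to the limit and d\'evissage, equivariant isomorphisms of Banach spaces
\begin{equation}\label{eq:comp}
H^n(X,\bB^{[i,j)})\cong\widetilde{H}^n\wo_EB^{[i,j)} .
\end{equation}

\begin{lemma}\label{lem:ES}
(1) One has $\widetilde{H}^1[\fm_r]\cong r'\otimes_EH$ as a representation of $\Gal_F\times G'$, where $H$ is a Banach representation of $G'$ and $r'$ is a twist of $r$ by powers of $\det r$ and $\varepsilon$.

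(2) There is $T\in1+\fm_r$ which kills $H^0(X,\co)$.
\end{lemma}

\begin{proof}
By the Eichler--Shimura relation \cite{Ca} and Chebotarev's theorem, each $\gamma\in\Gal_F$ acting on $\widetilde{H}^1[\fm_r]$ is killed by the characteristic polynomial of $r'(\gamma)$. By \cite{BLR} the action of $E[\Gal_F]$ factors through $\mathrm{End}(r')$, which gives (1).

The adelic group acts on $\widetilde{H}^0$ through the reduced norm, so $T_\fq^2-(\mathrm{N}\fq+1)^2S_\fq$ kills $\widetilde{H}^0$. If all these operators were in $\fm_r$, the semisimple representation $\ad r$ would have trace $2+\varepsilon+\varepsilon^{-1}$, which contradicts Schur's lemma. Now (2) follows from \eqref{eq:comp}.
\end{proof}

\begin{proposition}[Rodr\'iguez Camargo]\label{prop:RC}
(1) The $G'$-locally analytic functions on open subsets of $X$ are killed, at each point, by the nilpotent elements of $\ug'_\sigma$ which fix the line $y$.

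(2) Let $\kappa\in H^1(X,\co)$ be locally analytic. If $\sdeg\,\kappa=i\kappa$ and $\cI$ acts on $\kappa$ by $\varepsilon^j$, then $\sC\kappa=(i+2j)(i+2j+2)\kappa$.
\end{proposition}

\begin{proof}
Let $\co^{\la}$ be the sheaf of locally analytic functions on $|X|$. Part (1) is proved in \cite[\S~6.2]{RC}. Hence the Cartan quotient of the stabilizer of $y$ acts on $\co^{\la}$. By \cite[Thms.~6.2.6 and 7.2.1]{RC}, one has $H^1(X,\co)^{\la}=H^1(|X|,\co^{\la})$, and the Sen operator $\Theta$ of $\co^{\la}$ and of its cohomology is a constant element of this Cartan quotient. It remains to fix the normalizations.

Let $h_1,h_2$ be the basis of the Cartan quotient which has eigenvalues $(1,0)$ on the entries of $\theta(P_\sigma)$ and $(1,1)$ on $\upsilon$. Then $\sdeg=h_1+h_2$ and $\sC=(h_1-h_2)(h_1-h_2+2)$. The functions $\theta(a)^2/\upsilon$ and $\upsilon\prod_{\tau\neq\sigma}\det\theta(P_\tau)$ are invariant under $Z_K$, so they define local sections of $\co^{\la}$. Their weights are $(1,-1)$ and $(1,1)$, and $\cI$ acts on them by $\varepsilon$ and $\varepsilon^{-1}$. Therefore $\Theta=-h_2$ and $h_1-h_2=\sdeg+2\Theta$.
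\end{proof}

\subsection{The class attached to a highest weight vector}
Suppose that $0\neq w\in\pi_{\sigma,x}$ with $x\in\Omega_\sigma$. We may assume that $w$ and $x$ are defined over $E$. Choose $n$ such that $w$ is $n$-analytic. The line spanned by the row $(1,-x)$ has the same stabilizer as $x$.

By (M2) and (M3) there is $m_0\in\MM(C)$ whose row line is as close to that of $(1,-x)$ as we wish, and whose column line is algebraic. Changing the basis of the isocrystal, we assume that $y(m_0)=0$. Choose $a_0$ and $P_0^\sigma$ over $E$ close to $\theta(a)(m_0)$ and $\theta(P^\sigma)(m_0)$. For $P\in\prod_\tau M_2$ near $\theta(P)(m_0)$, write $(a,b)=a_0(1,-x)\gamma_\sigma$ and $P^\sigma=P_0^\sigma\gamma^\sigma$, with $\gamma\in\bG_n$ and $\det\gamma_\sigma=1$. Put $\Phi(P):=\gamma^{-1}w$. Since $w\in\pi_{\sigma,x}$, this is well defined and homogeneous of degree $k$ in $(a,b)$. So
\[
\Phi(P)=a^k\phi(z,P^\sigma),
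\]
where $\phi$ is analytic, nowhere zero, and takes its values in a Banach space contained in $\pi$. By the hypothesis on the identity matrix, $\Delta^{-\lambda_1}\Phi$ is equivariant under a neighbourhood of $1$ in $\prod_\tau\GL_2$. We write $\phi^{(j)}:=\partial_z^j\phi$.

Let $A$ be the space of homogeneous polynomials of degree $k$ in a row vector, with the action $(\gamma\beta)(u)=\sigma(\det\gamma)^{-\lambda_1}\beta(u\sigma(\gamma))$. The action of $\fs_\sigma$ defines a morphism of admissible representations
\[
\nabla:A\otimes\pi\longrightarrow\cY:=\Hom_E(\fs_\sigma,A\otimes\Pi^{\an}).
\]
It is injective, because $\pi$ has no $\mathrm{U}(\ug_\sigma)$-finite vector. By \cite[Prop.~6.4]{ST} it is a topological isomorphism onto a closed subrepresentation $\cY_0$.

Let $\psi_0(P)\in A\otimes\pi$ be the Taylor polynomial, whose value at $(1,u)$ is $\sum_{j\leq k}(u-z)^j\phi^{(j)}/j!$. It is the unique global section of $\co(k)$ with the same $k$-jet as $\Phi$, so $\psi_0$ is equivariant. Its derivative in $z$ is $(u-z)^k\phi^{(k+1)}/k!$. With $\rr:=(a,b)$, this gives for $\xi\in\fs_\sigma$
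\begin{equation}\label{eq:taylor}
(\nabla\psi_0)(\xi)=-\frac{1}{k!}\,(\rr\wedge\cdot)^k\,(\rr\wedge\rr\xi)\,a^{-k-2}\phi^{(k+1)} .
\end{equation}
In particular $a^{-k-2}\phi^{(k+1)}$ is equivariant under $\fs_\sigma$. Put
\[
\Psi:=\Delta^{-\lambda_1}\sum_{j=0}^k(-1)^j(k-j)!\,\Delta^j\,\frac{a^{k+1-j}}{c^{1+j}}\,\phi^{(j)},\qquad \Psi':=\Delta^{1-\lambda_2}\,\frac{\phi^{(k+1)}}{c^{k+2}} .
\]
Both functions are equivariant under the centre, and $\sdeg$ acts on them by $-\lambda_1-\lambda_2$.

\begin{lemma}\label{lem:calc}
(1) $(\sC-k(k+2))\Psi=4(-1)^{k+1}(k+1)\Psi'$.

(2) $\Psi$ is equivariant modulo $\Delta^{1-\lambda_2}$, and $\Psi'$ is equivariant modulo $\Delta^{2-\lambda_2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:fields} we have $\sh\Psi=(k+2)\Psi$, and the sum giving $\sff\Psi$ telescopes:
\[
\Delta^{\lambda_1}\sff\Psi=(k+1)!\,a^k\phi+(-1)^k\Delta^{k+1}a^{-1}c^{-k-1}\phi^{(k+1)} .
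\]
Applying $4\se$ gives (1).

The function $a/c$ is invariant under right translations modulo $\Delta$. This proves the assertion on $\Psi'$, and shows that $\Psi$ is equivariant modulo $\Delta^{1-\lambda_1}$. Let $\Xi$ be the image of $\Psi$ under an element of $\ug$, acting both on $P$ and on the values. By (1), $\sC-k(k+2)$ kills $\Xi$ modulo $\Delta^{k+1-\lambda_1}$. Suppose that $\Xi$ has order $j-\lambda_1$ along $\Delta=0$, with $1\leq j\leq k$. Its leading coefficient is homogeneous of degree $k-2j$, so $(k-2j)(k-2j+2)=k(k+2)$. This is false, and (2) follows.
\end{proof}

By (M2), the point $m_0$ has a basis of neighbourhoods $W$ which are torsors, under small compact open subgroups $K\subset G$, over discs $V=\{|y|\leq|p^N|\}$. Fix such a $W$, so small that $\Phi$ is defined on an affinoid containing $\theta(P)(W)$ and that the above equivariance properties hold for $K$. After enlarging $E$, the set $W$ is stable under $\cI$. It is also stable under a compact open subgroup $K'\subset G'$. Put $V':=\{|y|\geq|p^N|\}$. If $s_1,\dots,s_h$ represent $\cS/K$, then
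\[
X_V=(W\times\cS)/K=\bigsqcup_{i}W/Z_K .
\]

An element of $\bB_{\dR}^+/t^j$ is power bounded if its image under $\theta$ is. So we can substitute the period matrices into $\Psi$ on the part of $W$ above $V\cap V'$, where $c$ is invertible. The functions $\Psi(P(m))(s_i)$ are $Z_K$-invariant, and define a section of $\bB^{[-\lambda_1,2-\lambda_2)}$ on $X_{V\cap V'}$. This section is $\cI$-invariant and locally analytic for $K'$, and $\ug'_\sigma$ acts on it by the vector fields above. In the same way $t^{\lambda_2-1}\Psi'$ defines a locally analytic function $f\in\co(X_{V\cap V'})$.

By Lemma \ref{lem:calc} (2), the reduction modulo $t^{1-\lambda_2}$ of the first section is given by $\Psi(P(m))(s)$ for all $s\in\cS$. As $\Psi$ takes its values in $\pi$, this reduction is killed by $\fm_r$. For the same reason $f$ is killed by $\fm_r$.

The Mayer--Vietoris sequence of the covering $X=X_V\cup X_{V'}$ attaches to these two sections classes $\kappa\in H^1(X,\bB^{[-\lambda_1,2-\lambda_2)})$ and $[f]\in H^1(X,\co)$. They are locally analytic, since the connecting maps are continuous.

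\begin{proposition}\label{prop:vanish}
One has $[f]=0$.
\end{proposition}

\begin{proof}
Let $\overline{\kappa}$ be the reduction of $\kappa$ modulo $t^{1-\lambda_2}$. It is killed by $\fm_r$ and by $\sC-k(k+2)$. By \eqref{eq:comp} and Lemma \ref{lem:ES} (1),
\[
\overline{\kappa}\in\big(r'\otimes_EB^{[-\lambda_1,1-\lambda_2)}\big)^{\cI}\wo_EH .
\]
As $r'$ is $\sigma$-de Rham, $r'\otimes_EB_{\dR}^+$ is a direct sum of $\cI$-modules of the form $t^iB_{\dR}^+$. So the map of finite dimensional $\breve{E}$-vector spaces
\[
\big(r'\otimes_EB^{[-\lambda_1,2-\lambda_2)}\big)^{\cI}\longrightarrow\big(r'\otimes_EB^{[-\lambda_1,1-\lambda_2)}\big)^{\cI}
\]
is surjective. A linear section of it, tensored with the identity of $H$, commutes with $G'$. It sends $\overline{\kappa}$ to an $\cI$-invariant locally analytic lift $\kappa_1$, on which $\sC$ acts by $k(k+2)$ and $\sdeg$ acts by $-\lambda_1-\lambda_2$.

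Write $\kappa-\kappa_1=t^{1-\lambda_2}\kappa_2$ with $\kappa_2\in H^1(X,\co)$. Proposition \ref{prop:RC} (2) applies to $\kappa_2$ with $i=-\lambda_1-\lambda_2$ and $j=\lambda_2-1$. Here $i+2j=-k-2$, so $\sC\kappa_2=k(k+2)\kappa_2$. Hence $\sC\kappa=k(k+2)\kappa$, and we conclude by Lemma \ref{lem:calc} (1) and \eqref{eq:comp}.
\end{proof}

\subsection{Analytic continuation}
From now on $a,b,c,\rr,P$ denote their images under $\theta$.

\begin{lemma}\label{lem:g}
There is a $\Pi$-valued function $g$ on $\MM$ which is $G'$-locally analytic and killed by $\ug'_\sigma$, such that $\upsilon^{1-\lambda_2}c^{-k-2}g$ is $G$-equivariant on $\{c\neq0\}$ and $g(m_0)=\phi^{(k+1)}(P(m_0))$.
\end{lemma}

\begin{proof}
An element of the kernel of $\co(X_{V\cap V'})\to H^1(X,\co)$ is the difference of a function on $X_{V'}$ and a function on $X_V$, and this pair is unique up to $H^0(X,\co)$. Applying the operator $T$ of Lemma \ref{lem:ES} (2) to the pair, we get a well defined $K'$-equivariant map from the kernel to $\co(X_{V'})\oplus\co(X_V)$. It is continuous by the open mapping theorem.

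Let $(\eta,\eta_0)$ be the image of $f$. Then $\eta-\eta_0=Tf=f$. The functions $\eta$ and $\eta_0$ are locally analytic, and $\sff,\sh,\sdeg$ act on them as on $f$, namely by $0$, $k+2$ and $-\lambda_1-\lambda_2$. The formula for $f$ shows that $y^{k+2}f$ extends to $X_V$. We extend $\eta$ to $\{y\neq0\}$ by $f+\eta_0$. Then
\[
g:=\upsilon^{\lambda_2-1}c^{k+2}\eta
\]
extends to $\MM$, takes the required value at $m_0$, and is killed by $\sff$, $\sh$ and $\sdeg$. These three elements span the stabilizer of the line $y=0$. By Proposition \ref{prop:RC} (1), at a point where $y\neq0$ the function $g$ is also killed by a nilpotent element outside this stabilizer. So $\ug'_\sigma$ kills $g$ there, and everywhere by continuity.
\end{proof}

For a space $Y=\varinjlim Y_n$ of compact type and a Banach space $R$, we write $Y\wo R:=\varinjlim Y_n\wo R$.

\begin{lemma}\label{lem:identity}
Let $\fc$ be an equivariant function on $\MM$ with values in $\Hom_E(\fs_\sigma,A\otimes\Pi)$, which is $G'$-locally analytic and killed by $\ug'_\sigma$. If $\fc(m_0)\in\cY_0\wo C$, then $\fc$ belongs to $\cY_0\wo\co$ locally on $\MM$.
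\end{lemma}

\begin{proof}
Near a given point of $\MM$, the function $(\gamma',m)\mapsto\fc(\gamma'm)$ extends analytically to small $\gamma'\in\prod_\tau\GL_2$, and the extension does not depend on $\gamma'_\sigma$. It is thus a function $\widetilde{\fc}(\gamma',m)$ of $\gamma'\in\bH:=\prod_{\tau\neq\sigma}(1+p^jM_2)$, for some $j$. By (M3) we can choose a small $K''\subset G'$, a connected affinoid $U\subset K''\backslash\MM$ whose preimage $W'$ contains the given point, and $P_1\in\prod_{\tau\neq\sigma}\GL_2(\co(U))$ with $P^\sigma P_1^{-1}\in\bH(W')$. Put
\[
\cU:=\{(u,R)\mid u\in U,\ R\in\bH P_1(u)\}\cong U\times\bH,\qquad \iota:W'\to\cU,\quad m\mapsto(K''m,P^\sigma(m)).
\]
The function $\widetilde{\fc}(RP^\sigma(m)^{-1},m)$ is $K''$-invariant in $m$. It descends to a function $\fc_1$ on the affinoid $\cU$, and $\fc=\iota^*\fc_1$.

A small compact open subgroup $K_1\subset G$ acts compatibly on $W'$ and on $\cU$. For every $m\in W'(C)$, the set $\iota(mK_1)$ is Zariski dense in $\cU$. Indeed, $\cU$ is connected and \'etale over the homogeneous space $\bP^1\times\prod_{\tau\neq\sigma}\GL_2$ of $\prod_\tau\GL_2$, and $K_1\cap\bG_i$ is Zariski dense in $\bG_i$ for all $i$. In particular $\fc_1$ is $K_1$-equivariant. Now the action of $K_1$ on $\co(\cU)$ is locally analytic, because an open subgroup acts trivially modulo $p^2$ on a ring of definition of topologically finite type. Hence $\fc_1\in\cY\wo\co(\cU)$.

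Suppose that $\fc(m)\in\cY_0\wo C$ for one $m\in W'(C)$. If $\mu$ is a continuous linear form on $\cY$ which kills $\cY_0$, then $\mu(\fc_1)$ vanishes on $\iota(mK_1)$, so it is zero. By the Hahn--Banach theorem, $\fc_1\in\cY_0\wo\co(\cU)$. Call $W'$ good in this case, and bad otherwise. By equivariance, the condition $\fc(m)\in\cY_0\wo C$ depends only on $y(m)$. So the images under $y$ of the good sets and of the bad sets form two disjoint open subsets which cover the adic space $\bP^1$. The first contains $y(m_0)$, and $\bP^1$ is connected. Hence there is no bad set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
With $g$ as in Lemma \ref{lem:g}, put
\[
\fc(\xi):=-\frac{1}{k!}\,(\rr\wedge\cdot)^k\,(\rr\wedge\rr\xi)\,a^{-k-2}g,\qquad \xi\in\fs_\sigma .
\]
The factor in front of $g$ is a polynomial in the $G'$-invariant function $b/a$, which is defined on all of $\MM$. So $\fc$ is locally analytic and killed by $\ug'_\sigma$. It is equivariant: under $\gamma\in G$ the function $a^{-k-2}g$ acquires the factor $\sigma(\det\gamma)^{\lambda_2-1}$ and the wedge products acquire $\sigma(\det\gamma)^{k+1}$, and their product $\sigma(\det\gamma)^{\lambda_1}$ matches the twist in $A$. By \eqref{eq:taylor}, $\fc(m_0)=\nabla\psi_0(P(m_0))$.

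By Lemma \ref{lem:identity}, $\psi:=\nabla^{-1}\fc$ is an equivariant $A\otimes\pi$-valued function on $\MM$, and $\psi(m_0)=\psi_0(P(m_0))$. The function
\[
m\longmapsto\upsilon(m)^{-\lambda_1}\,\psi(m)(\rr(m))
\]
is then equivariant with values in $\pi$, so it is an element of $H^0(X,\co)[\fm_r]$. It is zero by Lemma \ref{lem:ES} (2). But its value at $m_0$ is a non-zero multiple of $\Phi(P(m_0))\neq0$. This contradiction shows that $\pi_{\sigma,x}=0$.
\end{proof}

\section{The locally analytic socle}

\subsection{From unitary groups to quaternion algebras}
We return to $\UU$, and identify $\UU(F^+\otimes\Q_p)$ with $G$ by means of the places $\widetilde{v}$. Let $\rho:\Gal_F\to\GL_2(E)$ be absolutely irreducible, with $\widehat{\Pi}(\rho)=\widehat{S}(U^p,E)[\fm_\rho]\neq0$. Hecke operators are normalized as in \cite[\S~3.1]{Di}. We identify characters of $\Gal_F$ with characters of $F^\times\backslash\bA_F^{\infty,\times}$.

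\begin{lemma}\label{lem:transfer}
Let $\sigma\in\Sigma_p$. After enlarging $E$, there are a quaternion algebra $B$ and a set $\cS$ as in \S~3, a continuous character $\chi$ of $\Gal_F$ whose weight at $\sigma$ is zero, and a closed $G$-equivariant embedding
\[
\widehat{\Pi}(\rho)\otimes\prod_v(\chi_{\widetilde{v}}\circ\det)\hookrightarrow\mathcal{C}(\cS,E)[\fm_{\rho\otimes\chi}].
\]
\end{lemma}

\begin{proof}
Let $\mathbf{Z}$ be the centre of $\UU$, that is, the torus of elements of norm one. The central Hecke operators generate a dense subgroup of $\mathbf{Z}(F^+)\backslash\mathbf{Z}(\bA_{F^+}^\infty)$ modulo the level. So this profinite group acts on $\widehat{\Pi}(\rho)$ by a character $\omega$. It embeds in $\Gal_F^{\mathrm{ab}}$, because the closure of $F^\times$ in $\bA_F^{\infty,\times}$, taken modulo $F^\times$, is torsion free and fixed by complex conjugation. After enlarging $E$, write $\omega=\omega_0\omega_1^2$ with $\omega_0$ of finite order. Then $\omega_0$ extends to $\Gal_F^{\mathrm{ab}}$ by Pontryagin duality, and $\omega_1^2$ extends as $\zeta\mapsto\omega_1(\zeta/\overline{\zeta})$. Let $\widetilde{\omega}$ be the resulting extension of $\omega$, and put $\chi(\zeta):=\widetilde{\omega}(\overline{\zeta})$. A character which factors through $\varepsilon$ is trivial on $\mathbf{Z}$ and may have any parallel weight. So we can arrange that $\chi$ has weight zero at $\sigma$.

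The similitude group $\mathbf{GU}$ is the quotient of $B^\times\times F^\times$ by $F^{+,\times}$, for a totally definite quaternion algebra $B$ split by $F$. Extend $\varphi\in\widehat{\Pi}(\rho)$ to the open subgroup $\mathbf{GU}(F^+)\bA_F^{\infty,\times}\UU(\bA_{F^+}^\infty)$ by $\gamma\zeta u\mapsto\widetilde{\omega}(\zeta)\varphi(u)$. This is well defined by Hasse's norm theorem. Extend further by zero to $\mathbf{GU}(\bA_{F^+}^\infty)$, and restrict to $(B\otimes\bA_{F^+}^\infty)^\times$. The latter group and the centre generate $\mathbf{GU}(\bA_{F^+}^\infty)$. So we get an isometric embedding into $\mathcal{C}(\cS,E)$, for a small enough tame level.

At a split place $\fq=\widetilde{\fq}\widetilde{\fq}^c$, an element $\beta\in B_\fq^\times$ is the product of the central element $(1,\det\beta)\in F_{\widetilde{\fq}}^\times\times F_{\widetilde{\fq}^c}^\times$ and of the element of $\UU(F^+_\fq)\cong\GL_2(F_{\widetilde{\fq}})$ which corresponds to $\beta$. Thus the action at $\fq$ is twisted by $\chi_{\widetilde{\fq}}\circ\det$. This gives both the equivariance and the Hecke eigenvalues.
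\end{proof}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Suppose that $\rho$ is absolutely irreducible, and de Rham at all places above $p$. Let $\pi\neq0$ be a closed subrepresentation of $\widehat{\Pi}(\rho)^{\an}$ with the infinitesimal character of some $L(\lambda)$. After a finite extension of $E$, it contains an irreducible representation $\widehat{\otimes}_{v}\pi_v$ in which each $\pi_v$ is either locally algebraic or a constituent of the locally analytic principal series of a locally algebraic character.
\end{theorem}

\begin{proof}
Let $J\subseteq\Sigma_p$ be minimal such that $\pi$ has a non-zero vector which is $\mathrm{U}(\ug_\tau)$-finite for all $\tau\notin J$. These vectors are the ones killed by the annihilators of the $L(\lambda_\tau)$, $\tau\notin J$, so they form a closed subrepresentation. We replace $\pi$ by it. By minimality, $\pi$ has no non-zero $\mathrm{U}(\ug_\sigma)$-finite vector for $\sigma\in J$.

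Let $\sigma\in J$ and take $\chi$ as in Lemma \ref{lem:transfer}. The twist does not change the action of $\ug_\sigma$, and $\rho\otimes\chi$ is $\sigma$-de Rham. By Theorem \ref{thm:global}, $\pi_{\sigma,x}=0$ for all $x\in\Omega_\sigma$. So Theorem \ref{thm:local} applies if $J\neq\emptyset$.

Let $\cP\subseteq G$ be the product of the upper Borel subgroups for $v\in S_J$ and of the groups $\GL_2(L_v)$ for $v\notin S_J$. Let $\mathcal{H}$ be its Levi factor. Recall that $\pi$ has a central character. By Theorem \ref{thm:local} and \cite[Prop.~3.2.12]{Em}, the centre of $\mathcal{H}$ has a non-zero eigenspace in the Jacquet module $J_{\cP}(\pi)$, after extending $E$. (If $J=\emptyset$, this eigenspace is $\pi$.) It is an admissible representation of $\mathcal{H}$, since $J_{\cP}(\pi)$ is essentially admissible \cite{Em}. It is locally algebraic, by the choice of $J$ and the hypothesis on the infinitesimal character. After extending $E$ again, we get an embedding
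\begin{equation}\label{eq:jac}
W_0\otimes\pi_0\hookrightarrow J_{\cP}(\pi)
\end{equation}
with $W_0$ algebraic and $\pi_0$ smooth, both absolutely irreducible.

As $\pi$ is very strongly admissible, Breuil's adjunction formula \cite[Thm.~4.3]{Br2} identifies the space $\Hom_{\mathcal{H}}(W_0\otimes\pi_0,J_{\cP}(\pi))$ with
\[
\Hom_G\Big(\mathcal{F}_{\overline{\cP}}^G\big((\mathrm{U}(\ug)\otimes_{\mathrm{U}(\overline{\mathfrak{p}})}W_0')^{\vee},\ \pi_0\otimes\delta_{\cP}^{-1}\big),\ \pi\Big).
\]
Here $\overline{\cP}$ is the opposite parabolic, $\overline{\mathfrak{p}}$ is its Lie algebra, $\delta_{\cP}$ is the modulus character and $\mathcal{F}_{\overline{\cP}}^G$ is the Orlik--Strauch functor. By \cite{OS} the source has finite length, and its constituents have the form stated in the theorem. The image of a non-zero map contains one of them.
\end{proof}

\begin{corollary}\label{cor:dR}
Suppose that $\overline{\rho}$ is absolutely irreducible and that $\rho$ is de Rham with distinct Hodge--Tate weights at all places above $p$. Then the conclusion of Theorem \ref{thm:main} holds for every non-zero closed subrepresentation of $\widehat{\Pi}(\rho)^{\an}$.
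\end{corollary}

\begin{proof}
By a theorem of Dospinescu, Pa\v{s}k\=unas and Schraen, $\widehat{\Pi}(\rho)^{\an}$ has the infinitesimal character determined by the Sen polynomial of $\rho$. (This is \cite[Thm.~1.1]{DPS}, applied to $\widehat{S}(U^p,E)_{\overline{\rho}}$ and the universal deformation of $\overline{\rho}$.) As the weights are distinct integers, it is the infinitesimal character of some $L(\lambda)$.
\end{proof}

Suppose now that $\rho_{\widetilde{v}}:=\rho|_{\Gal_{L_v}}$ is generic crystalline for all $v$. Let $\cW(\rho)$ be the set of isomorphism classes of the irreducible representations $\widehat{\otimes}_vI_v$ with $I_v\in\cW(\rho_{\widetilde{v}})$. This is the list of \cite[Conj.~4.1]{Di}.

\begin{theorem}\label{thm:cris}
Suppose that $\overline{\rho}$ is absolutely irreducible and that $\rho_{\widetilde{v}}$ is generic crystalline for all $v\in S_p$. Then every non-zero closed subrepresentation of $\widehat{\Pi}(\rho)^{\an}$ contains a member of $\cW(\rho)$, and
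\[
\soc_G\widehat{\Pi}(\rho)^{\an}\cong\bigoplus_{I\in\cW(\rho)}I^{\oplus m_I},\qquad m_I<\infty .
\]
If the Taylor--Wiles hypotheses hold and $\widehat{\Pi}(\rho)^{\lalg}\neq0$, then $m_I\geq1$ for all $I$.
\end{theorem}

\begin{proof}
Let $\pi\neq0$ be a closed subrepresentation. By the two preceding proofs, a closed subrepresentation of $\pi$ admits an embedding \eqref{eq:jac}.

We first show that $\pi_0$ has no supercuspidal factor. Suppose that it has one, at $v\notin S_J$. Let $\vartheta$ be a $\GL_2(\co_v)$-type of this factor, and put
\[
Y:=\Hom_{\GL_2(\co_v)}\big(\vartheta\otimes(\otimes_{\tau\in\Sigma_v}L(\lambda_\tau)),\ \widehat{S}(U^p,E)_{\overline{\rho}}\big).
\]
Then $Y[\fm_\rho]\neq0$. As a representation of a compact open subgroup $K^v\subset G^v$, the space $Y$ is a direct summand of a finite power of $\mathcal{C}(K^v,E)$. So its locally algebraic vectors are dense. They are sums of classical eigenforms. By classical local-global compatibility, the Galois representations of these forms are potentially crystalline at $\widetilde{v}$, with fixed weights and a fixed non-trivial inertial type. By \cite[Thm.~2.7.6]{Ki}, this condition defines a Zariski closed subset of the spectrum of $R_{\overline{\rho}}[1/p]$, where $R_{\overline{\rho}}$ is the global deformation ring. The radical ideal of this subset kills a dense subspace of $Y$, hence kills $Y$. So $\rho$ belongs to the subset, which is impossible since $\rho_{\widetilde{v}}$ is crystalline.

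It follows that $W_0\otimes\pi_0$, and hence $\pi$, has a non-zero Jacquet module for the Borel subgroup $B_p$ of $G$. Let $\delta$ be an eigencharacter in $J_{B_p}(\pi)$. Then $(\fm_\rho,\delta)$ is a point of the eigenvariety. We use the notation of \cite[\S~4.1]{Di}, where $s$ denotes a refinement and $\Sigma(z_s)$ its set of critical embeddings. It is shown there, by global triangulation and without the Taylor--Wiles hypotheses, that every such point has $\delta=(\delta_s)_{J'}^c$ with $J'\subseteq\Sigma(z_s)$. By the adjunction formula, $\pi$ contains one of the irreducible representations $I((\delta_s)^c_{J''}\delta_{B_p}^{-1})$ with $J''\supseteq J'$. This representation gives the point $(\fm_\rho,(\delta_s)^c_{J''})$ of the eigenvariety, so it belongs to $\cW(\rho)$. The members of $\cW(\rho)$ are defined over any $E$ containing the Frobenius eigenvalues, and $\Hom_G$ commutes with finite extensions of scalars. So no further extension of $E$ is needed.

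In particular, every irreducible closed subrepresentation belongs to $\cW(\rho)$. The space $\Hom_G(I,\widehat{\Pi}(\rho)^{\an})$ embeds in an eigenspace of the Jacquet module, so $m_I$ is finite. The last assertion is \cite[Cor.~4.6]{Di}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
A non-zero closed subrepresentation of $\widehat{\Pi}(\rho)$ has non-zero locally analytic vectors \cite[Thm.~7.1]{ST}, so it suffices to treat $\widehat{\Pi}(\rho)^{\an}$. In the crystalline case, the only member of $\cW(\rho_L)$ is locally algebraic. In the other case, $J=\emptyset$ in the proof of Theorem \ref{thm:main}. Otherwise \eqref{eq:jac} would give a point of the eigenvariety, and $\rho_L$ would be trianguline (see \cite[\S~3.2]{Di}).
\end{proof}

\appendix
\section{Modules over completed Weyl algebras}

\begin{lemma}\label{lem:gf}
Let $M$ be an $E$-Banach space, $M^0$ a bounded open lattice in $M$, and $z$ an endomorphism of $M^0$. Suppose that $\overline{M}:=M^0/\varpi$ is a finite module over a finitely generated commutative $k_E[z]$-algebra. Let $Z\subset\oE$ be compact. If $z-x$ has dense image on $M\otimes E(x)$ for all $x\in\oE\setminus Z$, then $\overline{M}$ is killed by a non-zero polynomial in $z$.
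\end{lemma}

\begin{proof}
By generic freeness there is $0\neq\beta\in k_E[z]$ such that $\overline{M}[1/\beta]$ is free over $k_E[z][1/\beta]$. We must show that it is zero. Suppose not. Choose an integral element $x$ of an unramified extension of $E$ whose reduction $\overline{x}$ is neither a root of $\beta$ nor the reduction of an element of $Z$. Then $z-\overline{x}$ is injective and not surjective on $\overline{M}\otimes k_E(\overline{x})$. So $z-x$ is an isometry which is not surjective, and its image is not dense.
\end{proof}

The next proof uses the usual Newton polygon estimate for a cyclic vector. For the spectra of $p$-adic differential modules in general, see \cite{Az}.

\begin{lemma}\label{lem:weyl}
Let $Q$ be a finite module over $\cA:=E\langle\xi_\tau\rangle_{\tau\in J}$, with commuting continuous $E$-linear operators $z_\tau$ such that $[\xi_\tau,z_{\tau'}]=p^n\delta_{\tau\tau'}$. Then $Q$ is projective. Fix $\sigma\in J$, and suppose that $z_\sigma-x$ has dense image on $Q\otimes E(x)$ for all $x$ outside a compact subset of $\oE$. Then, after a finite extension of $E$, the module $Q$ is a finite direct sum of submodules stable under all the $z_\tau$, on each of which $z_\sigma-a$ has spectral radius at most $|p^n|$ for some $a\in E$.
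\end{lemma}

\begin{proof}
The $z_\tau$ define an integrable connection on $Q$, so $Q$ is projective. We argue by induction on its rank $m\geq1$. Write $z:=z_\sigma$. Let $\cK$ be the completion of the fraction field of $\cA$ for the Gauss norm. Then $Q$ embeds topologically in $Q_{\cK}:=Q\otimes_{\cA}\cK$. The operator $z$ makes $Q_{\cK}$ a differential module for the derivation $-p^n\partial/\partial\xi_\sigma$, whose norm is $|p^n|$. Choose a cyclic vector $u\in Q_{\cK}$, and let $R\in\cK[T]$ be the monic polynomial of degree $m$ with $R(z)u=0$, the coefficients being written on the left.

We claim that $\max_\alpha|\alpha-a|$, where $\alpha$ runs over the roots of $R$, attains its minimum for $a\in\oE$. By the ultrametric inequality it suffices to find $a\in\oE$ closest to one given root $\alpha$. The closure of $E(\alpha)$ in $\cK(\alpha)$ is discretely valued, and its residue field lies in a finitely generated extension of $k_E$. If this residue field is algebraic over $k_E$, then it is finite and $\alpha\in\oE$. Otherwise some rational function of $\alpha$ has transcendental reduction. Factoring it, we find $a,c\in\oE$ such that $(\alpha-a)/c$ is a unit with transcendental reduction. This $a$ is closest to $\alpha$, which proves the claim.

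Extend $E$ so that it contains a minimizing $a$, and an element $c$ such that $|c|$ is the larger of $|p^n|$ and the minimum. Put $z':=(z-a)/c$. The polynomial $R':=c^{-m}R(a+cT)$ has integral coefficients. So $z'$ preserves the $\co_{\cK}$-lattice $\Lambda$ spanned by $u,z'u,\dots,z'^{\,m-1}u$. If $|c|=|p^n|$, we are done.

Suppose that $|c|>|p^n|$. Then $z'$ acts linearly on $\Lambda/\varpi$, and its characteristic polynomial is the reduction of $R'$. The lattice $Q^0:=Q\cap\Lambda$ is finite over $\co_E\langle\xi_\tau\rangle_\tau$, and $Q^0/\varpi$ is a submodule of $\Lambda/\varpi$ which spans it. By Lemma \ref{lem:gf}, $z'$ has a minimal polynomial over $k_E$ on $Q^0/\varpi$. After extending $E$, this polynomial splits. If it had a single root, all the roots of $R'$ would lie in one residue disc with centre in $E$, contrary to the choice of $a$.

So some polynomial in $z'$ is a non-trivial idempotent on $Q^0/\varpi$. By Hensel's lemma it lifts to an idempotent in the closure of $E[z]$ in the algebra of continuous endomorphisms of $Q$. This closure is commutative and commutes with the $z_\tau$. The maps $[\xi_\tau,\cdot]$ are derivations of it, so they kill its idempotents. Hence $Q$ is the direct sum of two stable submodules of smaller rank, and the induction hypothesis applies to them.
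\end{proof}

\begin{thebibliography}{DRC}

\bibitem[Ar]{Ar} K.~Ardakov, \emph{Equivariant $\mathcal{D}$-modules on rigid analytic spaces}, Ast\'erisque 423 (2021).

\bibitem[AW]{AW} K.~Ardakov, S.~Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. 178 (2013).

\bibitem[Az]{Az} T.~A.~Azzouz, \emph{Spectrum of $p$-adic linear differential equations I: the shape of the spectrum}, Selecta Math. 30 (2024).

\bibitem[BLR]{BLR} N.~Boston, H.~Lenstra, K.~Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).

\bibitem[Br1]{Br1} C.~Breuil, \emph{Remarks on some locally $\Q_p$-analytic representations of $\GL_2(F)$ in the crystalline case}, London Math. Soc. Lecture Note Ser. 393 (2012).

\bibitem[Br2]{Br2} C.~Breuil, \emph{Vers le socle localement analytique pour $\GL_n$ II}, Math. Ann. 361 (2015).

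\bibitem[BD]{BD} C.~Breuil, Y.~Ding, \emph{Bernstein eigenvarieties}, arXiv:2109.06696.

\bibitem[BHS]{BHS} C.~Breuil, E.~Hellmann, B.~Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).

\bibitem[Ca]{Ca} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).

\bibitem[Co]{Co} P.~Colmez, \emph{La s\'erie principale unitaire de $\GL_2(\Q_p)$: vecteurs localement analytiques}, London Math. Soc. Lecture Note Ser. 414 (2014).

\bibitem[DiP]{DiP} P.~Ding, \emph{Finite length of locally analytic vectors for $\GL_2(F)$ and $D_F^\times$}, arXiv:2610.15841.

\bibitem[Di]{Di} Y.~Ding, \emph{Companion points and locally analytic socle for $\GL_2(L)$}, arXiv:1602.08859.

\bibitem[DLB]{DLB} G.~Dospinescu, A.-C.~Le Bras, \emph{Rev\^etements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique}, Ann. of Math. 186 (2017).

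\bibitem[DPS]{DPS} G.~Dospinescu, V.~Pa\v{s}k\=unas, B.~Schraen, \emph{Infinitesimal characters in arithmetic families}, arXiv:2012.01041.

\bibitem[DRC]{DRC} G.~Dospinescu, J.~E.~Rodr\'iguez Camargo, \emph{A Jacquet--Langlands functor for $p$-adic locally analytic representations}, preprint (2024).

\bibitem[Em]{Em} M.~Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).

\bibitem[He]{He} Y.~He, \emph{Companion points and locally analytic socle conjecture for Steinberg case}, arXiv:2401.13242.

\bibitem[Ji1]{Ji1} Y.~Jiang, \emph{Classicality for Hilbert modular forms}, arXiv:2605.18426.

\bibitem[Ji2]{Ji2} Y.~Jiang, \emph{Fontaine operators and Vinberg semigroups}, arXiv:2611.35340.

\bibitem[Ki]{Ki} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[LSW]{LSW} Z.~Li, B.~Su, Z.~Wu, \emph{Locally analytic vectors in the completed cohomology of quaternionic Shimura curves}, arXiv:2601.13625.

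\bibitem[OS]{OS} S.~Orlik, M.~Strauch, \emph{On Jordan--H\"older series of some locally analytic representations}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Pa]{Pa} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves II}, Ann. of Math. 203 (2026).

\bibitem[QS]{QS} T.~Qiu, B.~Su, \emph{Locally analytic vectors in the completed cohomology of unitary Shimura curves}, arXiv:2505.10290.

\bibitem[RC]{RC} J.~E.~Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem[ST]{ST} P.~Schneider, J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

\bibitem[Sc1]{Sc1} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

\bibitem[Sc2]{Sc2} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

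\bibitem[SW1]{SW1} P.~Scholze, J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).

\bibitem[SW2]{SW2} P.~Scholze, J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207 (2020).

\bibitem[Wu]{Wu} Z.~Wu, \emph{Companion points on the eigenvariety with non-regular weights}, arXiv:2108.13879.

\end{thebibliography}
\end{document}
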